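\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ddb}{\partial\bar\partial}

\title{A gap theorem for holomorphic mappings of the unit ball which almost preserve hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Schwarz lemma in the unit ball of $\C^n$, $n \ge 3$, has a gap. A holomorphic self-map which is not an automorphism retains only a fraction $O(e^{-\varepsilon R})$ of the volume of a hyperbolic ball of radius $R$, where $\varepsilon > 0$ depends only on $n$. For maps that are equivariant under a lattice, we obtain a gap for all $n \ge 2$. Consequently, a map between closed complex hyperbolic manifolds of the same dimension $n \ge 2$ is either homotopic to a covering or loses a proportion of the volume that is bounded below in terms of $n$ alone.
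\end{abstract}

\section{Introduction}

Let $\B$ be the unit ball of $\C^n$, endowed with the complex hyperbolic metric
$$
g = \ddb \log \frac{1}{1-|z|^2}.
$$
Throughout, $\ddb f$ stands for the Hermitian form with matrix $(f_{z_j \bar z_k})$. We write $d_h$ for the hyperbolic distance, $V_h$ for the hyperbolic volume and $B_h(p,R)$ for the hyperbolic ball with center $p$ and radius $R$. With our normalization, $|z| = \tanh d_h(0,z)$ and $V_h(B_h(p,R)) \asymp e^{2nR}$ for $R \ge 1$. The normalized area measure on $\partial B_h(p,R)$ is denoted by $\sigma_{p,R}$.

If $F: \B \to \B$ is holomorphic, then by the Schwarz lemma, the form
$$
\gamma_F = g - F^*g
$$
is positive semidefinite. We call its trace $\mu_F = \tr_g \gamma_F \in [0,n]$ the {\em M\"obius distortion} of $F$, since for $n=1$ it is comparable to the quantity of that name in \cite{IN24}. If $\mu_F$ vanishes at one point, then $F$ is an automorphism.

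In the unit disk, many maps come close to equality in the Schwarz lemma at large scales. J.~Garnett and M.~Papadimitrakis \cite{GP91} described those which preserve the diameters of hyperbolic disks up to an additive constant. O.~Ivrii and A.~Nicolau \cite{IN24} studied those which retain a fixed proportion of the area of every large hyperbolic disk. They proved that these are exactly the maximal Blaschke products whose critical points satisfy the Carleson condition, and that every such sequence of points occurs. A larger class is treated in \cite{IN25}.

We ask how much volume a holomorphic self-map of the ball can retain when $n \ge 2$. By a theorem of H.~Alexander \cite{Al77}, finite Blaschke products have no counterpart here: proper self-maps are automorphisms. On the other hand, A.~B.~Aleksandrov \cite{Ale82} showed that inner functions do exist in the ball, so a self-map may send almost all of the sphere to the sphere without being proper. Other rigidity theorems assume high order contact with an isometry at a boundary point \cite{BK94, BKR23}, or properness together with H\"older regularity and symmetry \cite{HPS26}.

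Our first result makes no assumption on the boundary behaviour of $F$. It says that apart from the automorphisms, no map comes anywhere near preserving volume:

\begin{theorem}
\label{main-thm}
For each $n \ge 3$, there are constants $\varepsilon, C > 0$ with the following property. Let $F: \B \to \B$ be a holomorphic map which is not an automorphism, $p \in \B$ and $R \ge 1$. Then:
\begin{enumerate}
\item[{\em (1)}] $F$ loses volume exponentially:
$$
V_h \bigl( F(B_h(p,R)) \bigr) \, \le \, \frac{C}{\mu_F(p)} \, e^{-\varepsilon R} \, V_h (B_h(p,R)).
$$
\item[{\em (2)}] $F$ loses a fixed fraction of the distance in most directions:
$$
\sigma_{p,R} \bigl( \{ z : d_h(F(p),F(z)) > (1-\varepsilon) R \} \bigr) \, \le \, \frac{C}{\mu_F(p)} \, e^{-\varepsilon R}.
$$
\item[{\em (3)}] The set of points $\zeta \in \partial \B$ with
$$
\liminf_{r \to 1} \frac{1-|F(r\zeta)|}{(1-r)^{1-\varepsilon}} < \infty
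$$
has Hausdorff dimension at most $2n - \varepsilon$ in the Kor\'anyi metric $|1 - \langle \zeta, \eta \rangle|^{1/2}$. As the sphere has dimension $2n$ in this metric, the set has measure zero.
\end{enumerate}
\end{theorem}

\subsection*{Remarks}

\paragraph*{1.} All three statements fail in the disk for every finite Blaschke product of degree at least two. In the ball, Statement (3) says that the estimate $1-|F(r\zeta)| \lesssim (1-r)^{1-\varepsilon}$ on a set of radii of positive measure already forces $F$ to be an automorphism. No properness is needed, and $F$ need not have an angular derivative at any point.

\paragraph*{2.} Exponential decay is the correct order: the map $(z_1/2, z_2, \dots, z_n)$ retains a fraction comparable to $e^{-2R}$ of the volume of $B_h(0,R)$. The maps $z \mapsto (1-t)z$, $t \to 0$, show that the bounds have to involve $\mu_F(p)$.

\paragraph*{3.} The dimension of the target matters. The Whitney map
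$$
F(z) = (z_1, \dots, z_{n-1}, z_1z_n, \dots, z_{n-1}z_n, z_n^2)
$$
into the ball of $\C^{2n-1}$ satisfies $1-|F(z)|^2 = (1+|z_n|^2)(1-|z|^2)$, so (2) and (3) fail for it.

\paragraph*{4.} We do not know if Theorem \ref{main-thm} holds for $n = 2$. The assumption $n \ge 3$ enters only through Theorem \ref{positive-drift}. The constants in this paper come from compactness arguments and are not effective.

\subsection{Ball quotients}

Let $G = \aut(\B)$, let $\Gamma \subset G$ be a lattice and $\rho: \Gamma \to G$ a homomorphism. A map $F: \B \to \B$ is {\em equivariant} if $F \circ \varphi = \rho(\varphi) \circ F$ for all $\varphi \in \Gamma$. If $F$ is also holomorphic, then $\mu_F$ descends to $\Gamma \backslash \B$. For such maps, we can include the case $n = 2$:

\begin{theorem}
\label{lattice-thm}
For each $n \ge 2$, there is an $\varepsilon_n > 0$ with the following property. If $\Gamma \subset G$ is any lattice and $F$ is an equivariant holomorphic map, then either $F$ is an automorphism or the average of $\mu_F$ over $\Gamma \backslash \B$ is at least $n \varepsilon_n$.
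\end{theorem}

When $X = \Gamma \backslash \B$ is a closed manifold, the {\em volume} of $\rho$ is $\vol(\rho) = \int_X f^* dV_h$, where $f$ is any smooth equivariant map. It is known that $|\vol(\rho)| \le V_h(X)$. K.~Corlette \cite{Cor88} proved that equality holds only if $\rho$ is conjugate to the inclusion by an isometry, a strong form of Mostow rigidity; see also \cite{BCG95}. Theorem \ref{lattice-thm} shows that the maximal value is isolated, uniformly in $X$:

\begin{corollary}
\label{degree-cor}
Let $X = \Gamma \backslash \B$ and $Y$ be closed complex hyperbolic manifolds of dimension $n \ge 2$.
\begin{enumerate}
\item[{\em (a)}] If $\rho: \Gamma \to G$ satisfies $|\vol(\rho)| > (1-\varepsilon_n) V_h(X)$, then $\rho$ is conjugate to the inclusion by a holomorphic or antiholomorphic isometry of $\B$.
\item[{\em (b)}] If a continuous map $f: X \to Y$ is not homotopic to a locally isometric covering, then
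$$
|\deg f| \cdot V_h(Y) \le (1-\varepsilon_n) \, V_h(X).
$$
\item[{\em (c)}] If a surjective holomorphic map $f: X \to Y$ has ramification divisor $\mathcal R \ne 0$, then $\mathcal R \cdot K_X^{n-1} \ge \varepsilon_n \, K_X^n$.
\end{enumerate}
\end{corollary}

\subsection*{Remarks}

\paragraph*{1.} Since $\vol(\rho)$ is a characteristic number, there is a gap for each fixed $X$. The content of the corollary is that $\varepsilon_n$ does not depend on $X$. The stability results for volume rigidity known to us, such as \cite{BBCG12}, have constants which depend on the geometry of the manifolds.

\paragraph*{2.} There is no gap when $n=1$. For the double cover of a surface of genus $k \ge 2$ branched at two points, the ratio $|\deg f| \, V_h(Y)/V_h(X)$ equals $1 - 1/(2k-1)$. Part (c) says that in higher dimensions, critical sets cannot be sparse. Ramified maps do exist when $n = 2$, see \cite{Tol03}.

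\bigskip

The idea of the proofs is that the M\"obius distortion cannot stay small. Where it is small, $F$ is a small perturbation of an automorphism, and Section 2 constructs a compact space $\K$ of normalized perturbations. In Section 3, we show that $\log \mu$ has positive drift towards the boundary for every invariant measure on $\K$. The main tool is a component of the linearized projective Schwarzian derivative \cite{MM96} which is holomorphic along a family of complex geodesics. Section 4 deduces Theorem \ref{main-thm}, and Section 5 treats equivariant maps. The use of invariant measures on a projectivized space goes back to H.~Furstenberg \cite{Fur63}, the drift inequality of Section 4 is modelled on \cite{EM04}, and the passage from lattices to invariant measures is in the spirit of \cite{ABB17}.

\section{Preliminary observations}

From now on, $n \ge 2$ and constants depend only on $n$ unless indicated otherwise. We write $K = U(n) \subset G$ for the stabilizer of the origin. For $\varphi, \psi \in G$, we have $\gamma_{\psi \circ F \circ \varphi} = \varphi^* \gamma_F$. By the polar decomposition, we may therefore assume that $F$ is {\em normalized}: $F(0) = 0$ and the matrix $F'(0)$ is positive semidefinite.

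The following lemma is a version of the compactness of the Carath\'eodory class in the ball \cite{GHK02}:

\begin{lemma}
\label{near-identity}
If $F$ is normalized and $r<1$, then $|F(z) - z| \le C_r \, \mu_F(0)$ for $|z| \le r$.
\end{lemma}

\begin{proof}
Let $H = F'(0)$. Then $0 \le I - H \le I - H^2 = \gamma_F(0)$. For a unit vector $\zeta$, the function
$$
q(\lambda) = 1 - \frac{\langle F(\lambda \zeta), \zeta \rangle}{\lambda}, \qquad |\lambda| < 1,
$$
has non-negative real part by the Schwarz lemma, and $0 \le q(0) \le \mu_F(0)$. Hence $|q(\lambda)| \le \frac{1+|\lambda|}{1-|\lambda|} \, \mu_F(0)$. The function $f(z) = \langle z - F(z), z \rangle$ equals $|\lambda|^2 q(\lambda)$ at $z = \lambda\zeta$, so it is $O(\mu_F(0))$ on compact sets. Since $f$ is biharmonic in the Euclidean sense, the same bound holds for its derivatives $\partial f/\partial \bar z_j = z_j - F_j(z)$.
\end{proof}

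For a holomorphic vector field $h$ on $\B$, set
$$
\gamma_h = - \frac{d}{dt} \Big|_{t=0} (\id + th)^* g, \qquad t \in \mathbb{R}.
$$
One may replace $\id + th$ by the local flow of $h$, so the definition is independent of the choice of holomorphic coordinates.

\begin{corollary}
\label{compactness}
Let $F$ range over the holomorphic self-maps of $\B$ which are not automorphisms.
\begin{enumerate}
\item[{\em (a)}] The forms $\gamma_F/\mu_F(0)$ lie in a compact set for the topology of $C^\infty$ convergence on compact subsets of $\B$.
\item[{\em (b)}] The functions $\log \mu_F$ are $C_0$-Lipschitz with respect to $d_h$.
\item[{\em (c)}] If $\mu_{F_k}(0) \to 0$ and $\gamma_{F_k}/\mu_{F_k}(0) \to \gamma$, then $\gamma = \gamma_h$ for some holomorphic vector field $h$.
\end{enumerate}
\end{corollary}

\begin{proof}
Normalize $F$ and write $F = \id + th$ with $t = \mu_F(0)$. By Lemma \ref{near-identity}, the maps $h$ form a normal family. For $0 \le s \le t$, the maps $\id + sh$ send each ball $\{|z| \le r\}$ into itself. Taylor's formula in $s$ then gives $\gamma_F = t\gamma_h + O(t^2)$ in every $C^k$ norm on compact sets. This proves (a) and (c). In particular, $|\nabla \mu_F(0)| \le C_0 \, \mu_F(0)$, and (b) follows by precomposing with automorphisms.
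\end{proof}

Let $\mathcal X$ be the closure of the set of pairs $(\gamma_F/\mu_F(0), \, \mu_F(0))$. It is a compact metrizable space. For $(\gamma, t) \in \mathcal X$, we write $\mu = \tr_g \gamma$. Then $\mu(0) = 1$, $\mu > 0$ and $\log \mu$ is $C_0$-Lipschitz. The group $G$ acts continuously on $\mathcal X$ on the right by
$$
(\gamma, t) \cdot \varphi = \biggl( \frac{\varphi^* \gamma}{\mu(\varphi(0))}, \; t \, \mu(\varphi(0)) \biggr).
$$
The set
$$
\K = \{ \gamma : (\gamma, 0) \in \mathcal X \}
$$
is compact and $G$-invariant, and each of its elements is of the form $\gamma_h$.

\section{Invariant measures and their drift}

\subsection{Stationary functions}

The Cayley transform is a projective map which identifies $\B$ with the Siegel domain
$$
\U = \{ (z,w) \in \C^{n-1} \times \C : \, y > 0 \}, \qquad y = \im w - |z|^2,
$$
and the origin with $o = (0,i)$. In this model, $g = -\ddb \log y$. We write $\partial_u$ and $\partial_y$ for the derivatives in $\re w$ and $\im w$ with $z$ fixed, and $\bar a \cdot z = \sum \bar a_j z_j$. The {\em vertical half-planes} $\{z = \text{const}\}$ are the complex geodesics which pass through the point at infinity.

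Let $S \subset G$ be the group generated by the Heisenberg translations and the dilations
$$
(z,w) \mapsto (z + a, \, w + 2i \bar a \cdot z + i|a|^2 + b), \qquad a_t(z,w) = (e^{-t}z, \, e^{-2t}w),
$$
where $a \in \C^{n-1}$ and $b, t \in \mathbb{R}$. It acts simply transitively on $\U$. The vector fields
$$
L_j = \partial_{z_j} + 2i \bar z_j \, \partial_w, \qquad j = 1, \dots, n-1,
$$
commute, and they annihilate $y$ and all antiholomorphic functions. The fields $\sqrt y \, L_1, \dots, \sqrt y \, L_{n-1}, \, 2y \, \partial_w$ form an $S$-invariant orthonormal frame.

Let $m$ be an $S$-invariant probability measure on $\K$. We view $\gamma$ as a random form with law $m$ and write $\E$ for the expectation. A Borel function $f$ on $\K$ defines a random function on $\U$ by $s(o) \mapsto f(\gamma \cdot s)$, $s \in S$. We call such functions {\em stationary}. The law of a stationary function at a point of $\U$ does not depend on the point. If $X$ is an $S$-invariant vector field and both $f$ and $Xf$ come from continuous functions on $\K$, then differentiating this law along $X$ gives $\E[Xf] = 0$.

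The function $\log \mu$ is not stationary, but its derivatives along invariant vector fields are. They come from continuous functions on $\K$, so they are uniformly bounded. We define the {\em drift} of $m$ as
$$
\delta(m) = - \E [ \, y \, \partial_y \log \mu \, ].
$$
The hyperbolic Laplacian along the vertical half-planes is
$$
\Delta_w \, = \, 4y^2 \partial_w \partial_{\bar w} \, = \, (y \partial_u)^2 + (y \partial_y)^2 - y \partial_y.
$$
It follows that
\begin{equation}
\label{eq:drift}
\E[\Delta_w \log \mu] = \delta(m).
\end{equation}

\subsection{The linearized Schwarzian}

Let $\gamma = \gamma_h \in \K$. In Siegel coordinates, write $h = (h', h_0)$, where $h'$ has $n-1$ components, and put
$$
Q = h_0 - 2i \, \bar z \cdot h'.
$$
Since $y \circ (\id + th) = y + t \im Q + O(t^2)$, we have
\begin{equation}
\label{eq:potential}
\gamma = \ddb \biggl( \frac{\im Q}{y} \biggr).
\end{equation}
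Consider the symmetric $(n-1) \times (n-1)$ matrix
$$
D = (D_{jk}), \qquad D_{jk} = L_j L_k Q.
$$
Its entries are polynomials in $\bar z$ with holomorphic coefficients. Thus $D$ is real-analytic on $\U$ and {\em holomorphic on each vertical half-plane}.

The matrix $D$ is determined by $\gamma$. Indeed, by (\ref{eq:potential}),
$$
\gamma(L_j, \partial_w) \, = \, L_j \, \partial_{\bar w} \biggl( \frac{\im Q}{y} \biggr) \, = \, - L_j \biggl( \frac{\overline{\partial_w Q}}{2iy} + \frac{Q - \overline Q}{4y^2} \biggr).
$$
The functions $\overline Q$ and $\overline{\partial_w Q}$ are affine in $z$ with antiholomorphic coefficients, so they are annihilated by $L_jL_k$. Therefore,
$$
D_{jk} = -4 \, \sqrt y \, L_k \bigl[ \gamma( \sqrt y \, L_j, \, y \, \partial_w) \bigr].
$$
Only $S$-invariant vector fields appear on the right. Consequently, $D/\mu$ is stationary, and it comes from a continuous function on $\K$, as do its derivatives along invariant fields.

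We first deal with the degenerate case:

\begin{lemma}
\label{degenerate}
Suppose that almost surely, there is a vector $v \in \C^{n-1} \setminus \{0\}$ such that $\sum v_j v_k D_{jk} \equiv 0$ on $\U$. Then $\delta(m) = 1$.
\end{lemma}

\begin{proof}
{\em Step 1.} Fix such a form $\gamma = \gamma_h$ and a vector $v$. With $\lambda = \bar z \cdot v$ and $\partial_v = \sum v_j \partial_{z_j}$, the assumption reads
$$
\bigl( \partial_v^2 + 4i\lambda \, \partial_v \partial_w - 4 \lambda^2 \partial_w^2 \bigr) \bigl( h_0 - 2i \, \bar z \cdot h' \bigr) = 0.
$$
The left side is a polynomial in $\bar z$ with holomorphic coefficients, so all of its coefficients vanish. The terms of degree three and two give
$$
\partial_w^2 h' = 0, \qquad \lambda \, \partial_w^2 h_0 = 2 \, \bar z \cdot \partial_v \partial_w h'.
$$
Hence $\partial_w^3 h = 0$. Thus $h$ is a polynomial in $w$ whose coefficients are entire functions of $z$, and $Q$ is real-analytic on all of $\C^n$.

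\medskip

{\em Step 2.} We claim that $\im Q$ does not vanish identically on $\partial \U$. Otherwise, the local flow of $h$ would preserve $\partial \U$ and its two sides. By the theorem of Poincar\'e and Alexander \cite{Al74}, a local biholomorphism with this property is the restriction of an element of $G$. This would give $\gamma_h = 0$ on an open set, whereas $\mu > 0$.

\medskip

{\em Step 3.} Taking the trace of (\ref{eq:potential}) in the orthonormal frame above, we see that $\mu - (n+1) \im Q/y$ is real-analytic on $\C^n$. By Step 2, $y\mu$ extends real-analytically to $\partial \U$ and is non-zero at almost every point there. Hence for almost every $(z, \re w)$,
$$
-y \, \partial_y \log \mu \to 1 \qquad \text{as } y \to 0.
$$
The left side is uniformly bounded and has expectation $\delta(m)$ at every point. Averaging over $(z, \re w)$ in a cube and letting $y \to 0$, we obtain $\delta(m) = 1$.
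\end{proof}

\subsection{Positivity of the drift}

\begin{lemma}
\label{subharmonic}
For any $S$-invariant probability measure $m$ on $\K$, we have $\delta(m) \ge 0$. If $\delta(m) = 0$, then almost surely, $D \not\equiv 0$ and $\log |D|$ is harmonic on almost every vertical half-plane.
\end{lemma}

\begin{proof}
The event $\{D \equiv 0\}$ is $S$-invariant. If it has positive probability, then the conditional measure has drift $1$ by Lemma \ref{degenerate}. As the drift is linear in $m$, it is enough to consider measures for which $D \not\equiv 0$ almost surely.

For $\eta > 0$, let
$$
\Psi_\eta \, = \, \log \bigl( |D|^2 + \eta \mu^2 \bigr) \, = \, 2 \log \mu + \log \bigl( |D/\mu|^2 + \eta \bigr).
$$
The last term is stationary, so (\ref{eq:drift}) gives $\E[\Delta_w \Psi_\eta] = 2\delta(m)$ at every point. The function $\log(e^a + e^b)$ is convex, and its partial derivatives lie in $[0,1]$. Since $\log |D|$ is subharmonic in $w$, it follows that
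$$
\Delta_w \Psi_\eta \, \ge \, -2 \sup |\Delta_w \log \mu| \, \ge \, -C,
$$
uniformly in $\eta$ and $\gamma$.

As $\eta \to 0$, the functions $\Psi_\eta$ decrease to $\log |D|^2$, which is locally integrable because $D$ is real-analytic. The distribution $\Delta_w \log |D|^2$ is a positive measure. For a test function $\phi \ge 0$ on $\U$, Fatou's lemma yields
$$
0 \, \le \, \E \int \phi \, \Delta_w \log |D|^2 \, dV_h \, \le \, \liminf_{\eta \to 0} \, \E \int \phi \, \Delta_w \Psi_\eta \, dV_h \, = \, 2 \delta(m) \int \phi \, dV_h.
$$
Thus $\delta(m) \ge 0$. If $\delta(m) = 0$, then this measure vanishes almost surely, and Fubini's theorem completes the proof.
\end{proof}

\begin{theorem}
\label{positive-drift}
If $n \ge 3$, then $\delta(m) > 0$ for every $S$-invariant probability measure $m$ on $\K$.
\end{theorem}

\begin{proof}
Assume that $\delta(m) = 0$. Where $D \ne 0$, we have
$$
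\partial_w \partial_{\bar w} \log |D|^2 = \frac{|D \wedge \partial_w D|^2}{|D|^4}.
$$
Lemma \ref{subharmonic} then shows that almost surely, $D \not\equiv 0$ and $D \wedge \partial_w D \equiv 0$. In other words, the class $[D]$ in the projective space of symmetric matrices, which is defined on $\{D \ne 0\}$, depends only on $z$. Note also that $D \ne 0$ almost everywhere on $\U$. By stationarity and Fubini's theorem, $D$ is therefore almost surely non-zero at any given point.

Using the Fubini--Study norm, define
$$
\Theta = \sqrt y \, \sum_{j} \Bigl( \bigl| L_j [D] \bigr| + \bigl| \overline L_j [D] \bigr| \Bigr)
$$
where $D \ne 0$, and $\Theta = 0$ elsewhere. This function is finite and stationary. Since $[D]$ depends only on $z$, we have $\Theta(0,4i) = 2 \, \Theta(0,i)$ almost surely. As these two random variables have the same law, they vanish. Hence almost surely, $\Theta = 0$ almost everywhere, and $[D]$ is equal to a constant $[D^0]$ on some open set.

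Because $n - 1 \ge 2$, the complex quadratic form $D^0$ has an isotropic vector $v \ne 0$. Then $\sum v_j v_k D_{jk}$ vanishes on an open set, and so on all of $\U$. Lemma \ref{degenerate} gives $\delta(m) = 1$, a contradiction.
\end{proof}

\section{Exponential loss of volume}

In this section, $n \ge 3$. For a function $f$ on the ball, we write $M_T f(p) = \int f \, d\sigma_{p,T}$.

\subsection{A drift inequality}

\begin{lemma}
\label{one-step}
There is a $T > 0$ such that $M_T \log \mu \, (o) > 1$ for every $\gamma \in \K$.
\end{lemma}

\begin{proof}
Suppose that for every $T \in \mathbb{N}$, there is a $\gamma_T \in \K$ whose trace $\mu_T$ satisfies $M_T \log \mu_T(o) \le 1$. Define probability measures $m_T$ on $\K$ by
$$
\int f \, dm_T = \frac{1}{T} \int_0^T \int_K f(\gamma_T \cdot k a_t) \, dk \, dt,
$$
where $dk$ is the Haar measure. Let $m$ be a weak limit point as $T \to \infty$.

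The curve $t \mapsto a_t(o)$ is a geodesic of unit speed. For the continuous function $f(\gamma) = -\partial_y \log \mu(o)$, we have
$$
2 f(\gamma_T \cdot k a_t) = \frac{d}{dt} \log \mu_T (k a_t(o)).
$$
Hence $\int f \, dm_T = \frac{1}{2T} M_T \log \mu_T(o) \le \frac{1}{2T}$ and $\int f \, dm \le 0$. This will contradict Theorem \ref{positive-drift} once we know that $m$ is $S$-invariant.

Invariance under the dilations is clear. If $\tau$ is a Heisenberg translation, then $a_t \tau a_{-t} \to \id$ as $t \to \infty$. Let $S^-$ be the group generated by the dilations and the Heisenberg group which fixes the boundary point $0$. By the Iwasawa decomposition $G = KS^-$, we can write $a_t \tau a_{-t} = k_t b_t$ with $k_t \in K$, $b_t \in S^-$ and $b_t \to \id$. The map $b \mapsto a_{-t} b a_t$ fixes the dilations and contracts the Heisenberg subgroup of $S^-$. Thus $b'_t = a_{-t} b_t a_t \to \id$. Since
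$$
k a_t \tau = (k k_t) \, a_t \, b'_t,
$$
we find for every continuous function $f$ on $\K$ that
$$
\int_K f(\gamma \cdot k a_t \tau) \, dk - \int_K f(\gamma \cdot k a_t) \, dk \to 0 \qquad \text{as } t \to \infty,
$$
uniformly in $\gamma \in \K$. Therefore $m$ is invariant under $\tau$.
\end{proof}

We fix $T$ as in Lemma \ref{one-step} and return to the ball model. Let $F$ be a holomorphic self-map with $F(0) = 0$ which is not an automorphism. Set
$$
\Lambda(z) \, = \, \log \frac{1-|F(z)|^2}{1-|z|^2} \, = \, 2 \log \frac{\cosh d_h(0,z)}{\cosh d_h(0,F(z))}.
$$
This function plays the role of the lag function in \cite{GP91, IN24}. It is $4$-Lipschitz and satisfies
\begin{equation}
\label{eq:lag}
\ddb \Lambda = \gamma_F, \qquad \Lambda(z) \le 2 \bigl( d_h(0,z) - d_h(0,F(z)) \bigr).
\end{equation}

\begin{lemma}
\label{lyapunov}
There are constants $\kappa, c > 0$, independent of $F$, such that the function $W = \Lambda + \kappa \log \mu_F$ satisfies $M_T W \ge W + c$ on $\B$.
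\end{lemma}

\begin{proof}
By Lemma \ref{one-step} and the compactness of $\mathcal X$, there is a $\mu_0 > 0$, independent of $F$, such that
$$
M_T \log \mu_F(p) \ge \log \mu_F(p) + 1 \qquad \text{whenever } \mu_F(p) \le \mu_0.
$$
Here we precompose $F$ with an automorphism to move $p$ to the origin. At any point, we have $M_T \log \mu_F \ge \log \mu_F - C_0 T$ by Corollary \ref{compactness}(b).

The hyperbolic Laplacian of $\Lambda$ is a positive multiple of $\mu_F$. By Green's formula, $M_T \Lambda(p) - \Lambda(p)$ is the integral of $\mu_F$ against a fixed positive radial kernel on $B_h(p,T)$. Using Corollary \ref{compactness}(b) again, we obtain
$$
M_T \Lambda(p) \ge \Lambda(p) + c_1 \mu_F(p).
$$
Take $\kappa = c_1 \mu_0/(2C_0T)$. Then $M_T W - W \ge \kappa$ where $\mu_F \le \mu_0$, and $M_T W - W \ge c_1\mu_0/2$ elsewhere.
\end{proof}

\subsection{Proof of Theorem \ref{main-thm}}

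Each statement of the theorem becomes weaker as $\varepsilon$ decreases, so we may prove them with different values of $\varepsilon$. After composing with automorphisms, we may assume that $p = 0$ and $F(0) = 0$.

\begin{proof}[Proof of $(2)$]
The function $W$ is $C_1$-Lipschitz with $C_1 = 4 + \kappa C_0$. Choose $\theta > 0$ so small that $\theta \kappa \le 1$, $\theta C_1 T \le 1$ and $\theta C_1^2T^2 \le c/2$. As $e^{-x} \le 1 - x + x^2$ for $|x| \le 1$, Lemma \ref{lyapunov} gives
$$
M_T \, e^{-\theta W} \le e^{-\eta} \, e^{-\theta W}, \qquad \eta = \theta c/2.
$$

Consider the random walk with $Z_0 = 0$ in which $Z_{k+1}$ is uniformly distributed on $\partial B_h(Z_k,T)$. Then $e^{\eta k - \theta W(Z_k)}$ is a positive supermartingale. Given $R > 0$, let $\nu$ be the first time at which $d_h(0,Z_\nu) \ge R$. It is almost surely finite and $\nu \ge R/T$. By optional stopping,
$$
\E \, e^{-\theta W(Z_\nu)} \, \le \, e^{-\eta R/T} e^{-\theta W(0)} \, = \, e^{-\eta R/T} \mu_F(0)^{-\theta\kappa}.
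$$
The law of $Z_\nu$ is $K$-invariant. Its radial projection onto $\partial B_h(0,R)$ therefore has law $\sigma_{0,R}$, and lies within distance $T$ of $Z_\nu$. Since $W$ is Lipschitz, $W \le \Lambda + \kappa \log n$ and $\mu_F(0) \le n$, we conclude that
\begin{equation}
\label{eq:moment}
\int e^{-\theta \Lambda} \, d\sigma_{0,R} \le \frac{C}{\mu_F(0)} \, e^{-\eta R/T}.
\end{equation}

Choose $\varepsilon_0 \in (0,1/2)$ with $(2\theta + 1)\varepsilon_0 \le \eta/T$ and let
$$
E_R = \{ z \in \partial B_h(0,R) : d_h(0,F(z)) > (1-\varepsilon_0)R \}.
$$
By (\ref{eq:lag}), $\Lambda \le 2\varepsilon_0 R$ on $E_R$. Chebyshev's inequality and (\ref{eq:moment}) give
\begin{equation}
\label{eq:exceptional}
\sigma_{0,R}(E_R) \le \frac{C}{\mu_F(0)} \, e^{-\varepsilon_0 R}, \qquad R > 0,
\end{equation}
as desired.
\end{proof}

\begin{proof}[Proof of $(1)$]
The part of $F(B_h(0,R))$ which lies in $\overline{B_h(0,(1-\varepsilon_0)R)}$ has volume at most $C e^{-2n\varepsilon_0R} \, V_h(B_h(0,R))$. By the Schwarz lemma, the remaining part is covered by the image of the union of the sets $E_s$ with $(1-\varepsilon_0)R < s < R$. Integrating (\ref{eq:exceptional}) in polar coordinates, we see that this union has volume at most
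$$
\frac{C}{\mu_F(0)} \, e^{-\varepsilon_0 R/2} \, V_h(B_h(0,R)).
$$
Since $F$ does not increase volume, (1) holds with $\varepsilon = \varepsilon_0/2$.
\end{proof}

\begin{proof}[Proof of $(3)$]
Take $\varepsilon = \varepsilon_0/2$ and write $\zeta_R = (\tanh R) \, \zeta$. Let $A_R$ be the set of $\zeta \in \partial \B$ for which $E_R$ contains every point of $\partial B_h(0,R)$ within distance $1$ of $\zeta_R$. If $\zeta$ satisfies the condition in (3), then
$$
d_h(0,F(\zeta_R)) \ge (1-\varepsilon)R - O(1)
$$
for infinitely many integers $R$. Hence $\zeta \in A_R$ for infinitely many integers $R$.

For $\zeta, \zeta' \in \partial \B$ and $r = \tanh R$, we have
$$
\cosh d_h(\zeta_R, \zeta'_R) \, = \, \frac{|1 - r^2 \langle \zeta, \zeta' \rangle|}{1-r^2} \, \le \, 1 + e^{2R} \, |1 - \langle \zeta, \zeta' \rangle|.
$$
Thus the Kor\'anyi ball of radius $e^{-R}/2$ about any point of $A_R$ lies in the radial projection of $E_R$. Such a ball has measure comparable to $e^{-2nR}$. By (\ref{eq:exceptional}), a maximal $e^{-R}$-separated subset of $A_R$ has $O(e^{(2n-\varepsilon_0)R})$ points, with a constant depending on $F$. Therefore $\limsup_R A_R$ has dimension at most $2n - \varepsilon_0$.
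\end{proof}

\section{Equivariant mappings}

In this section, we show that $\K$ carries no measure which is invariant under all of $G$, and deduce Theorem \ref{lattice-thm} and Corollary \ref{degree-cor}.

\subsection{Line fields in dimension two}

Let $n = 2$. Recall that a complex geodesic is the intersection of $\B$ with a complex line. In homogeneous coordinates, the ball is given by the Hermitian form $|\zeta_1|^2 + |\zeta_2|^2 - |\zeta_0|^2$, and the {\em polar point} of a line is its orthogonal complement for this form. The lines which meet a complex geodesic $\Sigma$ orthogonally are those which join a point of $\Sigma$ to its polar point. One checks this by moving $\Sigma$ to $\{z_2 = 0\}$.

Given a field $v$ of complex lines, let $\Sigma_z$ be the complex geodesic through $z$ which is orthogonal to $v(z)$.

\begin{lemma}
\label{line-field}
There is no holomorphic line field $v$ on a non-empty open subset of $\B$ such that for every $z$, $v$ is orthogonal to $\Sigma_z$ at all points of $\Sigma_z$ near $z$.
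\end{lemma}

\begin{proof}
Suppose there is one. After applying an automorphism, we may assume that $v = (f,1)$ near the origin, where $f$ is holomorphic and $f(0) = 0$. The line through $z$ with direction $v(z)$ is
$$
\ell_z = \{ \zeta_1 = k \zeta_0 + f \zeta_2 \}, \qquad k = z_1 - f z_2.
$$
Its polar point is $[\bar k : 1 : -\bar f]$. Hence $\Sigma_z$ has direction
$$
N = (1, -\bar f) - \bar k z
$$
at $z$. The polar point $[p_0 : p_1 : p_2]$ of $\Sigma_z$ lies on $\ell_z$ and is orthogonal to $[1:z_1:z_2]$, so we can take
$$
p_0 = f \bar z_1 + \bar z_2, \qquad p_2 = 1 - k \bar z_1.
$$
By assumption, $\ell_{z'}$ passes through this point for all $z' \in \Sigma_z$ near $z$. Differentiating $p_1 = k(z')p_0 + f(z')p_2$ in $z'$ in the direction $N$, we obtain
\begin{equation}
\label{eq:pivot}
(f \bar z_1 + \bar z_2) \, \partial_N k + (1 - k \bar z_1) \, \partial_N f = 0.
\end{equation}

This is an identity between power series in $z$ and $\bar z$, which we may treat as independent variables. Setting the holomorphic variables equal to zero gives
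$$
\bar z_2 + \partial_1 f(0) - \partial_2 f(0) \, \overline{f(z)} = 0.
$$
It follows that $f = \alpha z_2$ with $|\alpha| = 1$, and so $k = z_1 - \alpha z_2^2$. At the point $z = (0,t)$, we now have $N = (1, -\bar\alpha \bar t \, (1-|t|^2))$ and
$$
\partial_N k = 1 + 2|t|^2(1-|t|^2), \qquad \partial_N f = -\bar t \, (1-|t|^2).
$$
The left side of (\ref{eq:pivot}) equals $\bar t \, |t|^2 (3 - 2|t|^2)$, which is not zero for small $t \ne 0$.
\end{proof}

\begin{theorem}
\label{no-invariant-measure}
For any $n \ge 2$, there is no $G$-invariant probability measure on $\K$.
\end{theorem}

\begin{proof}
Suppose $m$ is such a measure. The geodesic symmetry at $o$ belongs to $G$ and reverses the vector $\partial_y$ at $o$, so $\delta(m) = 0$. For $n \ge 3$, this contradicts Theorem \ref{positive-drift}. We assume from now on that $n = 2$.

\medskip

{\em Step 1.} For a holomorphic vector field $h$, consider the binary cubic form
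$$
\mathcal S(x,v) = \det \bigl( v, \, \partial_v^2 h(x) \bigr), \qquad v \in \C^2.
$$
It is the derivative at $t=0$ of the Wronskian $\det(\ell_t', \ell_t'')$ at $s = 0$ of the curve $\ell_t(s) = (\id + th)(x+sv)$. Projective maps take lines to lines and multiply the Wronskian of a curve by a non-vanishing factor. Hence the zero set of $\mathcal S$ transforms naturally under $G$ and under the Cayley transform.

In Siegel coordinates, $D$ is a scalar and $D(x) = \mathcal S(x, L_1)$, where $L_1 = (1, 2i\bar z)$ is orthogonal to the vertical half-plane through $x$.

\medskip

{\em Step 2.} Call a complex geodesic $\Sigma$ {\em free} if $\mathcal S(x,v) \ne 0$ for all $x \in \Sigma$ and all non-zero $v$ orthogonal to $\Sigma$ at $x$. Call it {\em null} if $\mathcal S(x,v) = 0$ for all such $x$ and $v$. By Lemma \ref{subharmonic}, almost surely, almost every vertical half-plane is free.

Since $m$ is $K$-invariant, we can fix a $\gamma = \gamma_h$ such that this conclusion holds for $\gamma \cdot k$ for almost every $k \in K$. For this $h$, the free geodesics are dense among all complex geodesics. In particular, $\mathcal S \not\equiv 0$.

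Any complex geodesic has the form $\varphi(\{z_2 = 0\})$ with $\varphi \in G$. The restriction of $\mathcal S$ to its normal directions is
$$
\lambda \mapsto \mathcal S \bigl( \varphi(\lambda,0), \, \partial_2 \varphi(\lambda,0) \bigr),
$$
which is holomorphic in the unit disk and depends continuously on $\varphi$. By Hurwitz's theorem, every complex geodesic is either free or null.

\medskip

{\em Step 3.} Choose a small open set on which the cubic $\mathcal S(z, \cdot)$ is non-zero and has the largest possible number of distinct roots. On this set, the roots form finitely many pointwise distinct holomorphic line fields. Let $v$ be one of them. Since $\mathcal S(z,v(z)) = 0$, the geodesic $\Sigma_z$ is not free, so it is null. The normal direction to $\Sigma_z$ is then a continuous root of $\mathcal S$ along $\Sigma_z$ which agrees with $v$ at $z$. It must agree with $v$ near $z$, which contradicts Lemma \ref{line-field}.
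\end{proof}

\subsection{Proofs of Theorem \ref{lattice-thm} and Corollary \ref{degree-cor}}

\begin{proof}[Proof of Theorem \ref{lattice-thm}]
If the theorem fails, there are lattices $\Gamma_k$ and equivariant holomorphic maps $F_k$, none of them an automorphism, such that the average of $\mu_{F_k}$ over $\Gamma_k \backslash \B$ tends to zero. The form $\gamma_{F_k}$ is $\Gamma_k$-invariant, so
$$
\varphi \mapsto \biggl( \frac{\varphi^* \gamma_{F_k}}{\mu_{F_k}(\varphi(0))}, \; \mu_{F_k}(\varphi(0)) \biggr)
$$
defines a map $\Gamma_k \backslash G \to \mathcal X$, which commutes with the right actions of $G$. The image $m_k$ of the Haar probability measure is therefore $G$-invariant. The integral of the second coordinate against $m_k$ tends to zero. Hence any weak limit point of $m_k$ is a $G$-invariant probability measure on $\K \times \{0\}$, contradicting Theorem \ref{no-invariant-measure}.
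\end{proof}

We will use two facts about harmonic maps, valid when $X = \Gamma \backslash \B$ is a closed manifold. By Corlette's theorem \cite{Cor88}, if $\rho(\Gamma)$ fixes no point of $\partial \B$, then there is an equivariant harmonic map $\B \to \B$. By the theorem of Siu \cite{Siu80}, in the equivariant form given in \cite{Cor88, CT89}, such a map is holomorphic or antiholomorphic as soon as it has real rank at least four at some point.

\begin{proof}[Proof of Corollary \ref{degree-cor}]
(a) We may assume that $\varepsilon_n < 1$, so that $\vol(\rho) \ne 0$. Suppose $\rho(\Gamma)$ fixes a boundary point, which we move to infinity in the Siegel model. Then the K\"ahler form has a $\rho(\Gamma)$-invariant primitive, a multiple of $d^c \log y$, and Stokes' theorem gives $\vol(\rho) = 0$. This is excluded, so there is an equivariant harmonic map $F$.

As $\vol(\rho) \ne 0$, the map $F$ has real rank $2n \ge 4$ somewhere. After composing $F$ with complex conjugation and conjugating $\rho$ accordingly if necessary, we may assume that $F$ is holomorphic. If $\gamma_1, \dots, \gamma_n \in [0,1]$ are the eigenvalues of $\gamma_F$, then the hyperbolic Jacobian of $F$ is
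$$
\prod_j (1 - \gamma_j) \, \le \, 1 - \max_j \gamma_j \, \le \, 1 - \frac{\mu_F}{n}.
$$
Integrating over $X$, we see that the average of $\mu_F$ is less than $n\varepsilon_n$. By Theorem \ref{lattice-thm}, $F$ is an automorphism, and it conjugates the inclusion to $\rho$.

(b) The homomorphism $\rho = f_*$ has volume $\deg f \cdot V_h(Y)$. If the inequality fails, then by (a), $\rho$ is conjugation by an isometry of $\B$. This isometry descends to a covering $X \to Y$. As both it and a lift of $f$ are $\rho$-equivariant, the covering is homotopic to $f$.

(c) Let $F$ be a lift of $f$. Up to a common positive factor, the classes of $K_X$ and $\mathcal R = K_X - f^*K_Y$ are represented by the $(1,1)$-forms associated with $g$ and $\gamma_F$. Thus $\mathcal R \cdot K_X^{n-1}/K_X^n$ is the average of $\mu_F/n$, and Theorem \ref{lattice-thm} applies.
\end{proof}

\end{document}
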